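\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R\!\operatorname{Hom}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
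\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Descendent theory for stable pairs of curves and surfaces on Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For stable pairs supported on surfaces and curves in an oriented toric or
projective Calabi-Yau 4-fold, the descendent partition function with a
tautological insertion is shown to be rational. The expansion at $q=\infty$
is computed in terms of pure pairs. For curves, the result is a functional
equation. Dimension reduction recovers the rationality theorem of
Pandharipande and Pixton for toric 3-folds, together with the functional
equation and the restriction of the nonzero poles to roots of unity.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Descendents}\label{intro}
By a theorem of Pandharipande and Pixton \cite{PP}, the equivariant descendent
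series of stable pairs on a nonsingular toric 3-fold are rational in $q$.
We will derive their theorem from a result in dimension 4 which holds for
pairs supported on surfaces as well as on curves.

Let $Y$ be a connected nonsingular quasi-projective 4-fold with a nowhere
vanishing 4-form. Let $\T$ be a torus which acts on $Y$ and preserves the form.
We assume
\begin{enumerate}
\item[$(\star)$] the complete $\T$-invariant subvarieties of dimension at most 2
all lie in a single complete closed subset of $Y$.
\end{enumerate}
There are two main examples. If $Y$ is toric, let $\T$ be the 3-dimensional
torus preserving the form. The subvarieties in $(\star)$ are then orbit closures.
If $Y$ is projective, $\T$ may be trivial. Let $\K$ be the fraction field of
$H^*_\T(\bullet,\Q)$. In the toric case, $\K=\Q(s_1,s_2,s_3)$.

Sheaf counting on $Y$ requires an orientation compatible with direct sums.
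We fix one, in the sense of Section \ref{orient}. Orientations exist, for
example, on the canonical bundle $K_X$ of any 3-fold and on every toric $Y$
which is projective over an affine variety.

A {\em stable pair} on $Y$ is a section
$$\OO_Y\stackrel{s}{\rightarrow}F$$
with 0-dimensional cokernel, where $F$ has complete support of dimension at
most 2 and has no nonzero 0-dimensional subsheaves. These are the
$\mathrm{PT}_0$ pairs of Bae, Kool, and Park \cite{BKP1,BKP2}. Let
$P_n(Y,\gamma,\beta)$ be the moduli space of stable pairs with
$$\ch_2(F)=\gamma\in H^4_c(Y,\Q),\quad \ch_3(F)=\beta\in H^6_c(Y,\Q),
\quad \chi(F)=n.$$
For $\gamma=0$, we obtain the usual stable pairs supported on curves. The
construction of Oh and Thomas \cite{OT} yields a virtual class of dimension
$n-\gamma^2/2$. The class is zero if $\gamma^2$ is odd, so we take
$\gamma^2$ to be even.

Let $F$ also denote the universal sheaf, and let $\pi$ be the projection along
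$Y$. For $\eta\in H^*_\T(Y,\Q)$, the descendents are
$$\tau_k(\eta)=\pi_*\big(\ch_{2+k}(F)\cdot\eta\big),\qquad k\geq 0.$$
A polynomial $\sD$ in the descendents can be evaluated on any $K$-theory class
$E$ with proper support. We write $\sD(E)$ for the result.

The symbol $e^m$ denotes a trivial line bundle of weight $m$ for an auxiliary
torus. For a perfect complex $G$, the Euler class is
$$\eu(Ge^m)=\sum_{i\geq 0}c_i(G)\,m^{\rk G-i}.$$
Fix an equivariant line bundle $L$ on $Y$. The tautological insertion of
\cite{Nek,CKM,BKP2} is
$$\st(F)=\eu\big(R\Gamma(F\otimes L)\,e^m\big).$$
We study the series
$$\ZZ^Y_{\gamma,\beta}(q\,|\,\sD)=\sum_n q^n
\int_{[P_n(Y,\gamma,\beta)]^{vir}}\st(F)\,\sD(F)\ \in\K(m)((q)).$$
The $\T$-fixed loci are compact by $(\star)$, and the integrals are defined by
localization. Our main result is the following.

\begin{Theorem}\label{rat}
For all $\gamma$, $\beta$, $L$, and $\sD$, the series
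$\ZZ^Y_{\gamma,\beta}(q\,|\,\sD)$ is the expansion at $q=0$ of a rational
function of $q$ with coefficients in $\K(m)$. The nonzero poles are roots of unity.
\end{Theorem}

No positivity is assumed of the classes, and the fixed loci need not be
isolated. The number of tautological factors in Theorem \ref{rat} is optimal.
With none, the series is a Laurent polynomial. With two or more, rationality
fails. See Proposition \ref{sharp}.

\subsection{Expansion at infinity}
There is a second notion of pair for surfaces \cite{GJL,BKP1}. A {\em pure pair},
or $\mathrm{PT}_1$ pair, is a section $\OO_Y\to F$ with cokernel of dimension at
most 1, where $F$ is pure of dimension 2 with complete support. Let
$P^1_n(Y,\gamma,\beta)$ be the moduli space. We count the pair with $F=0$ as both
stable and pure. While $P_n$ is empty for $n\ll0$, the space $P^1_n$ is empty
for $n\gg0$.

For a pure sheaf $G$ of dimension 1, let
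$$G^D=\mathcal{E}xt^3(G,\OO_Y),\qquad G^*=G^D\otimes L^{-1}e^{-m}.$$
We write $[P_n(Y,0,\beta)]^{*}$ for the virtual class with the orientation
transported by $G\mapsto G^*$. For $Y=K_X$, it is the usual virtual class.

\begin{Theorem}\label{inf}
The expansion at $q=\infty$ of the rational function
$\ZZ^Y_{\gamma,\beta}(q\,|\,\sD)$ is
$$\sum_{\beta_1+\beta_2=\beta}\ \sum_{n_1,n_2}(-q)^{-L\cdot\beta_2}q^{n_1-n_2}
\int\st(F)\,\st(G)\,\eu\big(\RHom(F,G^*)\big)\,\sD(F+G^*),$$
where the integral is over
$[P^1_{n_1}(Y,\gamma,\beta_1)]^{vir}\times[P_{n_2}(Y,0,\beta_2)]^{*}$,
and $F$ and $G$ are the universal sheaves of the two factors.
\end{Theorem}

If $\gamma=0$, the only pure pair is $F=0$. Define $\sD^*$ by
$\sD^*(G)=\sD(G^*)$. Theorem \ref{inf} then becomes the functional equation
\begin{equation}\label{fe}
\ZZ^Y_{0,\beta}(q^{-1}\,|\,\sD)=(-q)^{L\cdot\beta}\,\ZZ^Y_{0,\beta}(q\,|\,\sD^*),
\end{equation}
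with the transported orientation on the right side.

\subsection{Toric 3-folds}
Let $X$ be a nonsingular quasi-projective toric 3-fold. Let
$\ZZ^X_\beta(q\,|\,\prod_j\tau_{k_j}(\eta_j))$ be the equivariant descendent
series of \cite{PP}, and let $d_\beta=\int_\beta c_1(X)$. We apply
Theorems \ref{rat} and \ref{inf} to $Y=K_X$ and $\gamma=0$ to obtain the
following result.

\begin{Theorem}\label{three}
The series $\ZZ^X_\beta(q\,|\,\prod_j\tau_{k_j}(\eta_j))$ is the expansion of a
rational function of $q$ over $\Q(s_1,s_2,s_3)$ whose nonzero poles are roots of
unity. Moreover,
$$\ZZ^X_\beta\Big(q^{-1}\,\Big|\,\prod_j\tau_{k_j}(\eta_j)\Big)
=(-1)^{\sum_jk_j}\,q^{-d_\beta}\,
\ZZ^X_\beta\Big(q\,\Big|\,\prod_j\tau_{k_j}(\eta_j)\Big).$$
\end{Theorem}

The rationality claim is Theorem 1 of \cite{PP}. The functional equation is
conjectured for all 3-folds in \cite{P}. Our proof uses no relative theory
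and none of the results of \cite{PP}.

\subsection{Earlier work}
For 3-folds, rationality and the functional equation were proven by
wall-crossing in the Calabi-Yau case by Bridgeland and Toda \cite{Br,Toda}.
For descendents in superpositive classes, Anderson and Joyce \cite{AJ} prove
rationality. Karpov and Moreira \cite{KM} prove rationality and the functional
equation in such classes when $H^{p,0}(X)=0$ for $p>0$. Local curves are treated
by Schimpf \cite{Sch}, and primary insertions on 3-folds with nef anticanonical
class by Pardon \cite{Pardon}. For curves on 4-folds, closed formulas for the
tautological series are conjectured in special geometries in \cite{CKM,CT}.
Dimension reduction is studied in \cite{CKM,Park}. For surfaces, the two kinds of
pairs are compared in Hall algebras by Gholampour, Jiang, and Lo \cite{GJL}.

Our strategy of varying a slope and using periodicity is taken from
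\cite{Toda,Br}. The master spaces with flags are due to Mochizuki \cite{Mo} and
Joyce \cite{Joyce}, and the bracket of Section \ref{calc} is Joyce's.
Wall-crossing formulas for 4-folds were conjectured in \cite{GJT}, and a general
equivariant theory has been developed by Bojko, Kuhn, Liu, and Thimm \cite{BKLT}.
We prove the case we need directly, using the symmetrized pull-back of
\cite{KLT,BKLT} and the square-zero variables of \cite{GPS}.

Two further steps are needed here. The first is the construction of projective
moduli spaces which interpolate between pure and stable pairs. The second
concerns the tautological insertion, which makes the wall-crossing terms
non-polynomial in the slope. We restore polynomiality by coupling the pairs to
a second, dual, theory of pairs with framing $L$.

\subsection{Further directions}
We work in cohomology with the ordinary virtual class. The $K$-theoretic series
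of \cite{BKP2} and the reduced classes of \cite{BKP1} are not treated. We also do
not determine the exact orders of the poles.

\subsection{Plan of the paper}
The interpolating moduli spaces are constructed in Section \ref{moduli} and
their virtual classes in Section \ref{vir}. Section \ref{calc} contains the
algebra of residues, and Section \ref{wall} the wall-crossing formula.
Theorems \ref{rat} and \ref{inf} are proven in Section \ref{proof}. The reduction
to 3-folds is carried out in Section \ref{red}.

\section{Semistable pairs}\label{moduli}

\subsection{Definitions}
Fix a nonsingular projective equivariant compactification $\overline Y$ of $Y$
and a very ample equivariant line bundle $H$ on $\overline Y$. For a sheaf $E$ of
dimension at most 1, the degree $d(E)$ is defined by
$$\chi(E(k))=\chi(E)+k\,d(E),$$
and the slope is $\chi(E)/d(E)$.

Let $A$ be an equivariant line bundle on $Y$, extended to $\overline Y$.
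A {\em pair} with framing $A$ is a map $s:A\to F$, where $F$ has complete support
of dimension at most 2 and the cokernel has dimension at most 1. We always
assume either $A=\OO$ or $\dim F\leq1$. We use the notation
$$0\to A|_Z\to F\to Q\to0$$
for the image and the cokernel of $s$. Let $F_1\subset F$ be the maximal subsheaf
of dimension at most 1. The {\em class} of a pair on $Y$ is
$\alpha=(\gamma,\beta,n)$.

For $\mu\in\mathbb{R}$, a pair is {\em $\mu$-semistable} if
\begin{enumerate}
\item[(i)] $\chi(E)\leq\mu\,d(E)$ for every subsheaf $E\subset F_1$,
\item[(ii)] $\chi(E)\geq\mu\,d(E)$ for every quotient $E$ of $Q$.
\end{enumerate}
A nonzero subsheaf or quotient for which equality holds is {\em critical}.
For curves, these are the Le Potier pairs used in \cite{CT}.

\subsection{Bounds}
We will use three standard results about sheaves on projective space.
\begin{enumerate}
\item[(F1)] (Macaulay, Gotzmann \cite[Sections 4.2 and 4.3]{BH}.) Each coefficient
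of the Hilbert polynomial of a subscheme is bounded below in terms of the higher
coefficients. Let $P'$ be such a polynomial and let $k\geq k_0(P')$. If $Z$
imposes at most $P'(k)$ conditions on forms of degree $k$, then
$\chi(\OO_Z(t))\leq P'(t)$ for $t\gg0$.
\item[(F2)] (Le Potier, Simpson \cite[Section 3.3]{HL}.) Semistable sheaves of
dimension 1 and bounded degree satisfy
$$h^0(E(k))\leq d(E)\cdot\max\big(0,\ \chi(E)/d(E)+k+\text{const}\big).$$
Sheaves of dimension at most 1 form a bounded family if their degrees and Euler
characteristics are bounded above and the slopes of their quotients are bounded
below.
\item[(F3)] (\cite[Theorem 4.4]{La}.) Pure sheaves of dimension 2 form a bounded
family if the two leading coefficients of the Hilbert polynomial are fixed, the
maximal slope is bounded above, and $\chi$ is bounded below.
\end{enumerate}
Applying (F2) to Harder-Narasimhan factors gives the usual dichotomy. Fix a
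bounded family of sheaves of dimension at most 1 and a constant $C$. For $k\gg0$,
every subsheaf $E$ of a member of the family satisfies
\begin{equation}\label{dich}
h^1(E(k))=0\qquad\text{or}\qquad h^0(E(k))<k\,d(E)-C.
\end{equation}

For the rest of Section \ref{moduli}, we consider pairs on $\overline Y$, and we
fix the Hilbert polynomial of $F$ up to the constant term $n$.

\begin{Lemma}\label{bounds}
There is a constant $c$, independent of $n$, for which all pairs satisfy
$$d(Q)\leq c,\quad d(F_1)\leq c,\quad \chi(A|_Z)\geq-c,\quad \chi(F/F_1)\leq c.$$
No pairs exist if the linear coefficient of the Hilbert polynomial is lowered
by more than $c$.
\end{Lemma}

\begin{proof}
The Hilbert polynomials of $F$ and $\OO_Z$ have the same quadratic coefficient,
and their linear coefficients differ by $d(Q)$. Hence (F1) gives the bound on
$d(Q)$ and the last claim. The last claim applied to the pair $A\to F/F_1$ bounds
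$d(F_1)$. Only finitely many linear coefficients occur for $Z$, so $\chi(\OO_Z)$
is bounded below by (F1). If $A\neq\OO$, then $Z$ is a curve of bounded degree and
$A\cdot[Z]$ is bounded. The third inequality follows.

The sheaf $F/F_1$ is zero or pure of dimension 2. Each pure 2-dimensional
quotient of $F/F_1$ underlies a pair, so has slope bounded below by (F1). The
maximal slope of $F/F_1$ is therefore bounded above. By (F3), the sheaves $F/F_1$
with $\chi\geq0$ form a bounded family, which gives the fourth inequality.
\end{proof}

Consequently, every $\mu$-semistable pair satisfies
\begin{equation}\label{nbound}
-c+\mu\,d(Q)\ \leq\ n\ \leq\ c+\mu\,d(F_1).
\end{equation}
Semistability changes only at the {\em walls}, the rational numbers with
denominator at most $c$.

\begin{Lemma}\label{limits}
The following properties hold.
\begin{enumerate}
\item[(a)] For fixed $\mu$, the $\mu$-semistable pairs form a bounded family.
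They satisfy $n\geq-c$ if $\mu\geq0$, and $n\leq c$ if $\mu\leq0$.
\item[(b)] For fixed $n$, the $\mu$-semistable pairs are the stable pairs if
$\mu\gg0$ and the pure pairs if $\mu\ll0$.
\item[(c)] Suppose $\dim F=1$. For irrational $\mu\ll0$, there are no
$\mu$-semistable pairs for any $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{nbound}, finitely many $n$ occur for fixed $\mu$, and the inequalities
of (a) hold. In the sum $n=\chi(A|_Z)+\chi(Q)$, both terms are bounded below, so
both are bounded. Then $Z$ lies in finitely many Hilbert schemes, and $Q$ is
bounded by (F2). Hence $F$ is bounded.

For fixed $n$, the inequalities \eqref{nbound} force $d(Q)=0$ if $\mu\gg0$ and
$d(F_1)=0$ if $\mu\ll0$. Condition (i) excludes 0-dimensional subsheaves.
Conversely, stable pairs are bounded by the argument just given, and pure pairs
are bounded by (F3) and the proof of Lemma \ref{bounds}. So they are
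$\mu$-semistable for $\mu\gg0$ and $\mu\ll0$ respectively.

In (c), we have $F=F_1$, and \eqref{nbound} forces $d(Q)=d(F)$. Then $s=0$, and
(i) and (ii) imply $n=\mu\,d(F)$. This is impossible for irrational $\mu$.
\end{proof}

\subsection{Construction of the moduli spaces}

\begin{Proposition}\label{git}
For rational $\mu$, the stack of $\mu$-semistable pairs on $\overline Y$ with
Hilbert polynomial $P$ is a GIT quotient stack $[R^{ss}/GL(U)]$ with projective
good quotient.
\end{Proposition}

\begin{proof}
Take $l\gg k\gg0$. Let $U=\C^{P(k)}$ and $S=H^0(A(k))$. Let
$$R\subset\operatorname{Quot}\big(U\otimes\OO_{\overline Y}(-k),P\big)\times\Hom(S,U)$$
be the closed subscheme where $S\otimes\OO(-k)\to F$ factors through $A$. We use
the fractional linearization
$$\det H^0(F(l))^{\kappa}\otimes(\det U)^{-1},\qquad\kappa=\frac{k+\mu}{l+\mu}.$$
The quotient is projective since $\Hom(S,U)$ has no nonconstant invariants.

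A 1-parameter subgroup has a limit if and only if the image of $S$ lies in the
part of $U$ of nonnegative weight. For a subspace $U'\subset U$, let $F'\subset F$
be the subsheaf which it generates. By the Hilbert-Mumford criterion, a point is
semistable if and only if
\begin{align}
\dim U'&\leq\kappa\,\chi(F'(l))&&\text{for all }U',\label{hm1}\\
\dim U/U'&\geq\kappa\,\chi((F/F')(l))&&\text{for all }U'\supset\operatorname{im}S.
\label{hm2}
\end{align}
For fixed $k$, the sheaves $F'$ have finitely many Hilbert polynomials. As
$l\to\infty$, the number $\kappa\,\chi(E(l))$ tends to infinity if $\dim E=2$. If
$\dim E\leq1$, then
\begin{equation}\label{kap}
\kappa\,\chi(E(l))=(k+\mu)\,d(E)+\kappa\,\big(\chi(E)-\mu\,d(E)\big),
\end{equation}
and the last term tends to 0.

Consider first a $\mu$-semistable pair, with $U=H^0(F(k))$. Inequality
\eqref{hm1} is clear if $\dim F'=2$. Otherwise $F'\subset F_1$, and \eqref{hm1}
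follows from \eqref{dich}, \eqref{kap}, and (i). In \eqref{hm2}, let $Q'\subset Q$
be the image of $F'$. Then $F/F'=Q/Q'$ and
$$\dim U/U'\geq h^0(Q(k))-h^0(Q'(k)).$$
So \eqref{hm2} follows from \eqref{dich} for $Q'$, together with \eqref{kap} and (ii).

Conversely, consider a GIT semistable point. We first show $F$ lies in a bounded
family independent of $k$. By \eqref{hm2} for $U'=\operatorname{im}S$, the
cokernel $Q$ has dimension at most 1, so Lemma \ref{bounds} applies. Moreover,
$$\dim\operatorname{im}S\leq P(k)-(k+\mu)\,d(Q).$$
Fix $a$ with $A(a)$ globally generated, and take $a=0$ if $A=\OO$. Multiplying by
a general section of $A(a)$ shows $Z$ imposes at most $\dim\operatorname{im}S$
conditions on forms of degree $k-a$. The number of conditions is therefore at
most $P'(k-a)$, where $P'$ differs from the Hilbert polynomial of $Z$ by a
constant and belongs to a finite list independent of $k$. Here we use that $Z$ is
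a curve if $a\neq0$. After increasing the constant terms in the list, we may
assume $P'$ is the Hilbert polynomial of a subscheme. By (F1), $\chi(\OO_Z)$ is
bounded above. Hence $Z$ and $\chi(Q)$ are bounded.

For a quotient $E$ of $Q$, we apply \eqref{hm2} to the kernel of
$U\to H^0(E(k))$ and find
\begin{equation}\label{quo}
h^0(E(k))\geq(k+\mu)\,d(E).
\end{equation}
By (F2), the minimal slope of $Q$ is bounded below, and $Q$ is bounded. So $F$ is
bounded independently of $k$.

We may now assume $F$ is $k$-regular, as are the steps and quotients of the
torsion and Harder-Narasimhan filtrations of $F_1$ and $Q$. The map
$U\to H^0(F(k))$ is injective by \eqref{hm1}, so is an isomorphism. Conditions (i)
and (ii) need only be tested on these filtrations. There, (i) follows from
\eqref{hm1} and \eqref{kap}, and (ii) follows from \eqref{quo}.
\end{proof}

Passing to an associated graded pair does not change the support. The pairs
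supported in $Y$ therefore form a saturated open subset of $R^{ss}$. Its good
quotient is quasi-projective and has compact $\T$-fixed locus by $(\star)$.

If $\mu$ is not a wall, there are no critical subsheaves or quotients, and all
semistable points are stable. The automorphism group of a pair is open in an
affine space, so is trivial if finite. We obtain a fine moduli scheme
$\mathcal{B}^\mu_\alpha(A)$ of $\mu$-semistable pairs on $Y$ of class $\alpha$.

\section{Virtual classes}\label{vir}

\subsection{Orientations}\label{orient}
We work with tangent complexes. A {\em symmetric complex} is a perfect complex
$\bE$ with a nondegenerate quadratic form $\bE\cong\bE^\vee[-2]$. Suppose $\bE$ has
a self-dual filtration with middle piece $\bE'$ and outer pieces $\Lambda$ and
$\Lambda^\vee[-2]$. The orientations of $\bE$ and $\bE'$ then correspond. We
normalize the correspondence by the reduction formula
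$$\sqrt\eu(\bE)=\eu(\Lambda)\,\sqrt\eu(\bE')$$
for square root Euler classes \cite{OT,Park}, and say $\Lambda$ is {\em positive}.
Declaring $\Lambda^\vee[-2]$ to be positive instead changes the orientation by
$(-1)^{\rk\Lambda}$.

Let $\fM$ be the stack of sheaves on $Y$ with complete support of dimension at
most 2. The tangent complex
$$\bT(F)=\RHom(F,F)[1]$$
is symmetric by Serre duality. We use the trace form of the object $F[-1]$. The
stack $\fM$ is $(-2)$-shifted symplectic \cite{BD}. By the Darboux theorem
\cite{BBBJ}, the intrinsic normal cone is isotropic, as in \cite{OT}.

An {\em orientation} of $Y$ is an orientation of $\bT$ on $\fM$ with the following
property. If $\dim F'\leq1$, the orientation of $\bT(F\oplus F')$ is induced from
those of $\bT(F)$ and $\bT(F')$, with $\RHom(F,F')[1]$ positive.{\footnote{If
$H_*(Y,\Z)$ is free and even, $\bT$ has an orientation for each class in $K^0_c(Y)$,
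and the property holds up to a sign cocycle \cite{CGJ,Boj,JU}. On the free
subgroup generated by sheaves of dimension at most 1, the Euler form vanishes. The
cocycle is therefore symmetric there and can be removed. We then orient one class
in each coset freely.}} The latter complex has rank 0 by Riemann-Roch.

Let $p:Y=K_X\to X$ be the canonical bundle of a 3-fold. Then $\bT(F)$ has a
self-dual filtration with pieces
$$\bT_X=\RHom_X(p_*F,p_*F)[1]\quad\text{and}\quad\bT_X^\vee[-2].$$
We declare $\bT_X$ to be positive. The direct sum property holds up to
$(-1)^{\chi(p_*F',p_*F)}$. The sign is trivial for curves, and is removed in
general by multiplying the orientation by $(-1)^{c_1c_2(p_*F)}$. On curves, the
orientation is preserved by $F\mapsto F^D$ and by tensoring with line bundles
from $X$, since both operations preserve the filtration.

\begin{Lemma}\label{twist}
For any orientation of $Y$, tensoring by $H^4$ preserves the orientation of
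sheaves of dimension 1.
\end{Lemma}

\begin{proof}
Tensoring by $H$ changes the orientation by a locally constant sign $\sigma(F)$
which is multiplicative under direct sums. Two general sections of $H$ give an
exact sequence
$$0\to F\to F(1)^{\oplus2}\to F(2)\to0.$$
Degenerating to the split sequence shows $\sigma(F)\,\sigma(F(2))=1$. Hence
$\prod_{i=0}^3\sigma(F(i))=1$.
\end{proof}

From now on, we replace $H$ by $H^4$.

\subsection{Obstruction theory of pairs}
Let $\fP$ be the stack of pairs on $Y$ with framing $A$. Let $I=[A\to F]$, with
$A$ in degree 0, and let
$$\bS=\RHom(I,I)_0[1].$$
The traceless endomorphism complex is supported on the support of $F$, so $\bS$
is symmetric. It has a self-dual filtration with pieces
\begin{equation}\label{filt}
\RHom(A,F),\qquad\bT(F),\qquad\RHom(A,F)^\vee[-2].
\end{equation}
We orient $\bS$ by declaring $\RHom(A,F)$ to be positive.

\begin{Lemma}\label{obs}
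The complex $\bS$ defines an obstruction theory on $\fP$ for which the intrinsic
normal cone is isotropic.
\end{Lemma}

\begin{proof}
We may assume $A=\OO$. For the first claim, we show the deformations of a pair
over an Artinian base are equivalent to the deformations of $I$ on $\overline Y$
with trivialized determinant.

Let $\mathcal I$ be a deformation of the complex. Away from the support of $F$,
the determinant gives an isomorphism $\mathcal I\to\OO$. The dual
$\mathcal I^\vee$ has Tor-amplitude in degrees $\geq-1$, and in degrees $\geq0$
away from the support of $Q$. The supports of $F$ and $Q$ have codimension at
least 2 and 3 respectively. The local cohomology of $\mathcal I^\vee$ along the
support of $F$ therefore vanishes in degrees less than 2. So the map
$\mathcal I\to\OO$ extends uniquely. Its cone restricts to $F$ over the closed
point and is thus a flat family of sheaves. We have constructed the inverse
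equivalence.

The derived stack of pairs has tangent complex $\RHom(I,F)$, which maps to both
$\bS$ and $\bT$. The two quadratic forms have the same pull-back by additivity of
the trace. Since the intrinsic normal cone of $\fP$ maps to that of $\fM$,
isotropy follows.
\end{proof}

On the loci of stable and pure pairs, $\bS$ is the obstruction theory of
\cite{BKP1}.

\subsection{Smooth pull-back}\label{pull}
We recall the symmetrized pull-back \cite{KLT,BKLT} in the case of a smooth map.
Let $\mathfrak X$ be $\fM$, $\fP$, or their product, with symmetric complex $\bE$.
Let $N$ be a quasi-projective scheme with a linearized torus action and a smooth
equivariant map to $\mathfrak X$. By Jouanolou's construction, there is an
equivariant affine bundle $N'\to N$ with $N'$ affine. Pull-back identifies the
equivariant Chow groups of $N$ and $N'$.

Let $K$ be the tangent bundle of $N'$ relative to $\mathfrak X$. Since $N'$ is
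affine, the connecting map of cotangent complexes lifts uniquely to the
obstruction theory. Together with the adjoint map, we obtain
\begin{equation}\label{monad}
K^\vee[-3]\to\bE\to K[1].
\end{equation}
The groups $H^4(N',K\otimes K)$ and $H^3(N',K\otimes K)$ vanish. So the composition
has a self-dual null-homotopy, unique up to homotopy. The total complex of
\eqref{monad} is then symmetric of amplitude $[0,2]$. We orient it with $K$ positive.

The fiber of $\bE\to K[1]$ is an obstruction theory for $N'$, and the term
$K^\vee[-3]$ affects only degrees $\geq2$. The total complex is therefore also an
obstruction theory. The cone is pulled back from $\mathfrak X$, so is isotropic.
The construction of \cite{OT} now gives a class on $N'$, and hence a class
$[N]^{vir}$. We will use the following properties.
\begin{enumerate}
\item[(V1)] If $g:N_1\to N_2$ is smooth, then $[N_1]^{vir}=g^*[N_2]^{vir}$. Indeed,
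on an affine bundle the two symmetric complexes differ by a summand
$T_g\oplus T_g^\vee[-2]$, which changes neither the orthogonal bundle nor the cone.
In particular, $[N]^{vir}$ is independent of $N'$ and is the usual class if $N$ is
open in $\mathfrak X$.
\item[(V2)] The class of a product is the product of the classes, by the Whitney
formula for $\sqrt\eu$.
\item[(V3)] Suppose a factor $\C^*$ of the torus acts trivially on $\mathfrak X$.
The localization formula \cite[Theorem 7.1]{OT}, applied on $N'$, gives
$$[N]^{vir}=\iota_*\frac{[N^{\C^*}]^{vir}}{\sqrt\eu(N^{vir})}.$$
The class of the fixed locus is defined by the weight 0 part of \eqref{monad}. The
denominator is the product of $\sqrt\eu(\bE^{mov})$ and the Euler class of the
moving part of $T_{N/\mathfrak X}$.
\end{enumerate}

\section{Residue calculus}\label{calc}

\subsection{States}
Let $\bD$ be the free supercommutative $\K$-algebra on the symbols $\tau_k(\eta)$,
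taken to be $H^*_\T(\bullet)$-linear in $\eta$. For a class
$\alpha=(\gamma,\beta,n)$, let $\bD_\alpha$ be the quotient by the following
relations. Descendents of negative cohomological degree vanish. Descendents of
degree 0 equal the numbers determined by $\alpha$. If $\gamma=0$, then
$\tau_0(\eta)=0$.

A {\em state} of class $\alpha$ is a linear functional on $\bD_\alpha$ together
with a {\em framing} $A\in K_\T(Y)$. A {\em curve state} is a state with
$\gamma=0$. The state $1_A$ of class 0 and framing $A$ is evaluation at $F=0$.
We also allow values in extensions of $\K$ and framings which involve auxiliary
weights.

The substitutions $F\mapsto F+F'$, $F\mapsto Fe^z$, and $F\mapsto F\otimes H^k$ act
on descendents by universal formulas, polynomial in $z$ and $k$. For example,
$$\sD(Fe^z)=e^{z\partial}\,\sD,\qquad\partial\,\tau_k(\eta)=\tau_{k-1}(\eta),$$
where $\partial$ is a derivation and $\tau_{-1}=0$.

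Since $Y^\T$ is compact, the intersection pairing on $H^*_\T(Y)\otimes\K$ is
perfect. By Grothendieck-Riemann-Roch and the K\"unneth formula, the Chern classes
of $\RHom(F,F')$ are universal elements of $\bD\otimes\bD$. Similarly, the Chern
classes of $\RHom(A,F)$ are elements of $\bD$. We use these elements to define
Euler classes as series in the inverse of the auxiliary weight. If $F'$ is a
curve, $\RHom(F,F')$ has rank 0, and Serre duality gives
\begin{equation}\label{sym}
\eu\big(\RHom(F,F'e^z)\big)=\eu\big(\RHom(F'e^z,F)\big).
\end{equation}
The identity holds for the universal elements because the Todd class of $Y$ has
only terms of even complex degree.

\subsection{Product and bracket}
Let $y'$ be a curve state with framing $A'$, and let $y$ be a state with framing
$A$. Write $F'$ and $F$ for the corresponding sheaves. We define a state $y'*_wy$
with framing $A'e^w+A$ and values in $\K((w^{-1}))$ by
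$$(y'*_wy)(\sD)=(y'\otimes y)\Big(\sD(F'e^w+F)\cdot\Omega(w)\Big),$$
where
\begin{equation}\label{omega}
\Omega(w)=\frac{\eu\big(\RHom(F,F'e^w)\big)}
{\eu\big(\RHom(A,F'e^w)\big)\,\eu\big(\RHom(A'e^w,F)\big)}.
\end{equation}
For a curve state $x$ with framing 0, the {\em bracket} is
$$[x,y]=\Res_z\ x*_zy,$$
where $\Res_z$ is the coefficient of $z^{-1}$. The bracket has the same framing
as $y$. Both operations add classes.

\begin{Lemma}\label{der}
We have $[x,\,y'*_wy]=[x,y']*_wy+y'*_w[x,y]$.
\end{Lemma}

\begin{proof}
Let $E$ be the sheaf corresponding to $x$, and let
$$G=\RHom(F-A,E),\qquad G'=\RHom(F'-A',E).$$
Each of the three terms is obtained by applying $x\otimes y'\otimes y$ to a residue
in $z$ of
$$\sD(Ee^z+F'e^w+F)\cdot\Omega(w)\cdot\eu(Ge^z)\cdot\eu(G'e^{z-w}).$$
For the first term, we take the coefficient of $z^{-1}$ in the expansion at
$z=\infty$. For the second, we take the residue at $z=w$. For the third, we use
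\eqref{sym} and take the residue at $z=0$.

The expression is a sum of multiples of $z^a(z-w)^bw^c$. The total degree
$a+b+c$ is bounded above, and finitely many terms occur in each total degree. The
Lemma follows from the residue theorem applied to each term.
\end{proof}

Taking $A'=0$ and applying $\Res_w$, we find
\begin{equation}\label{jacobi}
[x,[x',y]]-[x',[x,y]]=[[x,x'],y].
\end{equation}
So the operators $[x,-]$ span a Lie algebra.

\begin{Lemma}\label{faith}
Let $x$ be a curve state of class $\alpha$ and framing 0. Let $A$ be a line bundle
with $r=\chi(A,E)>0$ for sheaves $E$ of class $\alpha$. If $[x,1_A]=0$, then
$[x,y]=0$ for all states $y$.
\end{Lemma}

\begin{proof}
Let $G=\RHom(A,E)$. Then
$$c_{r-1}(Ge^z)/\eu(Ge^z)=r\,z^{-1}+O(z^{-2}).$$
Hence, for $\sD\in\bD_\alpha$ with $\partial\sD=0$,
$$0=[x,1_A]\big(\sD\cdot c_{r-1}(G)\big)=r\,x(\sD).$$
Every value of $[x,y]$ is obtained by applying $x$ to the residue of a series on
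which $\partial$ acts as $d/dz$. Such a residue is annihilated by $\partial$.
\end{proof}

\section{Wall-crossing}\label{wall}

\subsection{Formula}
For irrational $\mu$, integration over $[\mathcal B^\mu_\alpha(A)]^{vir}$ defines a
state of class $\alpha$ and framing $A$. Let $\sB^\mu(A)$ be the formal sum of
these states over $\alpha$.

We also need a dual theory for curves. Let $\sC^\mu$ be the sum of curve states
with framing $-L^{-1}$ whose term of class $(0,\beta,n)$ is
\begin{equation}\label{dual}
\sD\ \mapsto\ (-1)^{n+L\cdot\beta}
\int_{[\mathcal B^{-\mu}_{(0,\beta,-n)}(L)]^{vir}}\sD(G^D).
\end{equation}
Here, $L\to G$ is the universal pair, and the orientation is transported by
$G\mapsto G^D$. For rational $\mu$, the superscripts $\mu\pm$ denote the one-sided
limits in each class.

\begin{Proposition}\label{wc}
There are curve states $\sM_\alpha$ with framing 0, indexed by the classes of
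nonzero pure sheaves of dimension 1, for which the operators
$$W_\mu=\exp\Big(\sum_{\alpha\text{ of slope }\mu}[\sM_\alpha,-]\Big)$$
satisfy
$$\sB^{\mu+}(A)=W_\mu\,\sB^{\mu-}(A),\qquad\sC^{\mu+}=W_\mu\,\sC^{\mu-}.$$
The states of slope $\mu+1$ are obtained from those of slope $\mu$ by tensoring
with $H$.
\end{Proposition}

By the last claim of Lemma \ref{bounds}, only finitely many terms contribute to
each class. In the proof, we fix $\mu$, finitely many framings, and a finite set of
classes which contains the classes of all the graded pieces that arise.

\subsection{Flags}
Let $V(F)=H^0(F(k))$ for $k\gg0$. By boundedness, $V$ is exact on the sheaves under
consideration and defines vector bundles on their moduli. For curves, the
construction below applies equally to the exact functor
\begin{equation}\label{dualV}
G\mapsto V(G^D)^\vee.
\end{equation}

Let $N$ be at least as large as all the dimensions of $V$ which occur. Choose
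rational weights $\theta_1>\dots>\theta_N$ for which the averages
$$\theta_I=\frac1{|I|}\sum_{i\in I}\theta_i$$
over nonempty subsets $I\subset\{1,\dots,N\}$ are distinct. A {\em flag with
label $J$} is a filtration
$$0=V_0\subset V_1\subset\dots\subset V_N=V(F)$$
in which $V_i/V_{i-1}$ is a line for $i\in J$ and zero otherwise. Critical
subsheaves and quotients inherit flags, with labels contained in $J$.

For $t\in\Q$, a $\mu$-semistable pair with a flag is {\em $t$-semistable} if the
label $I$ of every critical subsheaf satisfies $\theta_I\leq t$ and the label of
every critical quotient satisfies $\theta_I\geq t$.

The condition is GIT semistability on the flag bundle over $R^{ss}$, relative to
the good quotient of Proposition \ref{git}, for the relatively ample linearization
$$\bigotimes_{i\in J}(V_i/V_{i-1})^{t-\theta_i}.$$
Indeed, a 1-parameter subgroup with limit in $R^{ss}$ corresponds to a filtration
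$F^{\geq j}$ in which the subsheaves $F^{\geq j}$ for $j>0$ and the quotients
$F/F^{\geq j}$ for $j\leq0$ are critical or zero. The Hilbert-Mumford weight is the
sum of $|I|(t-\theta_I)$ over these subsheaves and $|I|(\theta_I-t)$ over these
quotients.

If $t\neq\theta_I$ for all $I\subset J$, we obtain a fine moduli scheme, projective
over the good quotient and smooth over $\fP$. Let $\sB^t_J$ be the state given by
integrating $\sD(F)\,\eu(T_{fl})$ against the virtual class, where $T_{fl}$ is the
tangent bundle along the flag varieties. For $t\gg0$, the condition says there are
no critical quotients, so the moduli space is the full flag bundle over
$\mathcal B^{\mu+}$. For $t\ll0$, it is the flag bundle over $\mathcal B^{\mu-}$.
By (V1), in classes with $\dim V=|J|$,
\begin{equation}\label{ends}
\sB_J^{\pm\infty}=|J|!\ \sB^{\mu\pm}(A).
\end{equation}

For each $I$, choose an element $i\in I$ and let $\ell=V_i/V_{i-1}$. Let
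$M_{\alpha,I}$ parameterize semistable sheaves of class $\alpha$ and slope $\mu$,
with a flag of label $I$ and a nonzero vector in $\ell$. We require
$\theta_{I'}<\theta_I$ for the label $I'$ of every nonzero proper subsheaf of slope
$\mu$. The space $M_{\alpha,I}$ is smooth over $\fM$. It is a quasi-projective
scheme with compact $\T$-fixed locus, since it occurs as a $\C^*$-fixed locus below
for $\gamma=0$ and $J=I$. Let $\sM_I$ be the sum over $\alpha$ of the states with
framing 0 given by integrating $\sD\cdot\eu(T_{fl})$ over $[M_{\alpha,I}]^{vir}$.

\subsection{Master space}

\begin{Lemma}\label{simple}
For $I\subset J$ and $t=\theta_I$, we have
$\sB_J^{t+}-\sB_J^{t-}=[\sM_I,\sB^t_{J\setminus I}]$.
\end{Lemma}

\begin{proof}
Over the stack of $t$-semistable pairs with flags of label $J$, consider the
$\mathbf P^1$-bundle of points $[u:v]$ with $u\in\ell$ and $v\in\C$. Let
$\mathcal N$ be the open locus defined by the conditions
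\begin{enumerate}
\item[$\bullet$] $u\neq0$ if there is a critical quotient with label $I$,
\item[$\bullet$] $v\neq0$ if there is a critical subsheaf with label $I$.
\end{enumerate}
Since the averages are distinct, a nontrivial filtration of weight 0 consists of a
single critical subsheaf or quotient with label $I$. Perturb the linearization by
a small multiple of the tangent bundle along $\mathbf P^1$. Such a filtration then
has positive weight if the corresponding condition above holds, and negative
weight otherwise. So $\mathcal N$ is a GIT quotient without strictly semistable
points. It is a fine moduli scheme, projective over the good quotient and smooth
over $\fP$.

Let $\C^*$ scale $u$ with weight $-z$. There are three kinds of fixed loci.

The locus $u=0$ is the moduli space for $t+$, with normal bundle $\ell e^{-z}$. The
locus $v=0$ is the moduli space for $t-$, with normal bundle $\ell^\vee e^z$.

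At the remaining fixed points, $\C^*$ acts by automorphisms of the pair and the
flag, with weight $z$ on $\ell$. The two opposite filtrations defined by the grading
have opposite Hilbert-Mumford weights, so both weights vanish. Hence
$$F=F_0\oplus Ee^z,$$
where $s$ maps to $F_0$ and the flag is a sum of flags with labels $J\setminus I$
and $I$. Such a sum is $t$-semistable if and only if both summands are. The vector
$u/v$ trivializes $\ell$. These fixed loci are therefore the products of the spaces
$M_{\alpha,I}$ with the spaces of $t$-semistable pairs of label $J\setminus I$.

Let $I_0=[A\to F_0]$. On such a product, the universal complex is
$I_0\oplus Ee^z[-1]$. The fixed part of $\bS$ is the orthogonal sum of
$\RHom(I_0,I_0)_0[1]$ and $\bT(E)$, with the product obstruction
theory.{\footnote{Taking the traceless part changes the form on $\bT(E)$ by a
product of two traces. Each trace factors through local cohomology along a curve,
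which begins in degree 3. The correction therefore vanishes on the affine bundle of
Section \ref{pull}.}} The moving part is the sum of
$$\RHom(I_0,Ee^z)=-\RHom(F_0-A,Ee^z)$$
and its dual. By \eqref{filt} and the direct sum property of the orientation, the
displayed complex is positive. The moving part of $T_{\mathcal N/\fP}$ is the
moving part of $T_{fl}$.

We apply (V3) to $\sD(F)\,\eu(T_{fl})\cap[\mathcal N]^{vir}$ and push forward to the
good quotient. Since $\C^*$ acts trivially there, the result is polynomial in $z$.
So the coefficient of $z^{-1}$ in the expansion at $z=\infty$ vanishes. We then
integrate by $\T$-localization. The loci $u=0$ and $v=0$ contribute
$-\sB^{t+}_J(\sD)$ and $\sB^{t-}_J(\sD)$. On the products, the Euler class of the
moving part of $T_{fl}$ cancels. By (V2) and \eqref{omega}, the products contribute
$[\sM_I,\sB^t_{J\setminus I}](\sD)$.
\end{proof}

\subsection{Proof of Proposition \ref{wc}}
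Introduce commuting variables $\epsilon_1,\dots,\epsilon_N$ with $\epsilon_i^2=0$.
Let $\epsilon_J=\prod_{i\in J}\epsilon_i$ and $\xi=\sum_i\epsilon_i$, so that
$$\xi^j=j!\sum_{|J|=j}\epsilon_J.$$
A tilde will indicate that the term of class $\alpha$ is multiplied by
$\xi^{\dim V(\alpha)}$. By \eqref{ends} and Lemma \ref{simple},
\begin{equation}\label{g}
\widetilde\sB^{\mu+}(A)=g\ \widetilde\sB^{\mu-}(A),\qquad
g=\prod_I\big(1+\epsilon_I[\sM_I,-]\big),
\end{equation}
where the factors are applied in increasing order of $\theta_I$. Each factor is an
exponential. By \eqref{jacobi} and the Baker-Campbell-Hausdorff formula,
$$\log g=\sum_\alpha\ \sum_{|J|=\dim V(\alpha)}\epsilon_J\,[x_{\alpha,J},-]$$
for curve states $x_{\alpha,J}$ of slope $\mu$, independent of $A$.

Take $A=H^{-j}$ with $j+\mu>0$, and restrict \eqref{g} to curve classes with
$\chi=\mu d$. In these classes, $\sB^{\mu-}(A)=1_A$ by condition (i). So
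$g\cdot1_A$ is symmetric in the variables $\epsilon_i$. By induction on the degree
of $\alpha$, the state $[x_{\alpha,J},1_A]$ is independent of $J$, and then so is
the operator $[x_{\alpha,J},-]$ by Lemma \ref{faith}. We write the operator as
$|J|!\,[\sM_\alpha,-]$. Then $g=\widetilde W_\mu$. Since $\xi^N\neq0$, the first
formula of the Proposition follows from \eqref{g}.

By the same induction, the operators $[\sM_\alpha,-]$ are determined by the equation
$$W_\mu\,1_A=\sB^{\mu+}(A)\quad\text{in curve classes with }\chi=\mu d$$
for any one framing $A=H^{-j}$ with $j+\mu>0$. They are therefore independent of $k$,
$N$, the weights, and the finite sets which we fixed. Tensoring sheaves and framings
by $H$ preserves the bracket and, by Lemma \ref{twist}, the orientations of curves.
It takes the equation for $(\mu,j)$ to the equation for $(\mu+1,j-1)$. The last
claim of the Proposition follows.

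For the dual theory, we apply \eqref{g} to pairs $L\to G$ at the wall $-\mu$. We use
the functor \eqref{dualV} and the weights $-\theta_i$ in reverse order. Duality and
the annihilator flag identify the resulting spaces of sheaves with the spaces
$M_{\alpha,I}$. The virtual classes agree by our choice of orientation.

For $G'=E^D$, we have $G'e^z=(Ee^{-z})^D$. By Serre duality,
$$\eu\big(\RHom(L,G'e^z)\big)^{-1}
=(-1)^{\chi(E\otimes L)}\,\eu\big(\RHom(L^{-1},Ee^{-z})\big).$$
The right side is the factor in \eqref{omega} for the framing $-L^{-1}$, and the sign
is absorbed by the sign in \eqref{dual}. The numerator of \eqref{omega} is unchanged
by \eqref{sym}. The substitution $z\mapsto-z$ changes the sign of the residue. So
$\widetilde\sC^{\mu-}$ is obtained from $\widetilde\sC^{\mu+}$ by applying the
factors $1-\epsilon_I[\sM_I,-]$ in decreasing order of $\theta_I$. The product is
$g^{-1}=\widetilde W_\mu^{-1}$. \qed

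\section{Rationality}\label{proof}

\subsection{Interpolation}
Fix $\gamma$, $\beta$, and $\sD$. For a formal sum $y$ of states, let
$$\ZZ(y)=\sum_nq^n\,y_{(\gamma,\beta,n)}(\sD).$$
By Lemma \ref{bounds}, we may discard curve states of degree greater than $c$ in
what follows. For irrational $\mu$, define
$$\sL^\mu=\sC^\mu*_{-m}\sB^\mu(\OO).$$
The values of $\sL^\mu$ lie in $\K((m^{-1}))$, and the framing
$$A_0=\OO-L^{-1}e^{-m}$$
has rank 0. By Lemma \ref{der}, $W_\mu$ is the exponential of a derivation of the
product. Proposition \ref{wc} then gives
\begin{equation}\label{Lwc}
\sL^{\mu+}=W_\mu\,\sL^{\mu-}.
\end{equation}

\begin{Lemma}\label{interp}
The series $\ZZ(\sL^\mu)$ is a Laurent polynomial in $q$. Each coefficient
stabilizes as $\mu\to\pm\infty$. The limit at $+\infty$ is
$\ZZ^Y_{\gamma,\beta}(q\,|\,\sD)$, and the limit at $-\infty$ is the series of
Theorem \ref{inf}.
\end{Lemma}

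\begin{proof}
The first claim follows from Lemma \ref{limits}(a). For $\mu\gg0$, only the term of
class 0 of $\sC^\mu$ survives, by Lemma \ref{limits}(c). For this term,
$\Omega(-m)=\st(F)$. The limit at $+\infty$ now follows from Lemma \ref{limits}(b).

For $\mu<0$, the Euler characteristics which occur in $\sB^\mu(\OO)$ and $\sC^\mu$ are
uniformly bounded above by Lemma \ref{limits}(a). So each coefficient of
$\ZZ(\sL^\mu)$ involves a fixed finite set of classes. By Lemma \ref{limits}(b), the
limit is a sum of integrals over pure pairs $\OO\to F$ and stable pairs
$L\to G\otimes L$.

Let $G$ have class $(0,\beta_2,n_2)$. The sheaf of the state $\sC^\mu$ is
$F'=(G\otimes L)^D$. We have
$$F'e^{-m}=G^*,\qquad\chi(F')=-n_2-L\cdot\beta_2,$$
and, by Serre duality,
$$\eu\big(R\Gamma(G^*)\big)^{-1}=(-1)^{n_2+L\cdot\beta_2}\,\st(G).$$
The sign in \eqref{dual} is $(-1)^{n_2}$. Substituting in \eqref{omega} gives the
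series of Theorem \ref{inf}.
\end{proof}

\subsection{Polynomiality}
For a curve state $x$ and $k\in\Z$, let $x(k)$ be the state obtained by tensoring
with $H^k$. If $x$ has degree $d$, the Euler characteristic increases by $kd$.

\begin{Lemma}\label{poly}
Let $x$ be a curve state with framing 0, and let $\sD\in\bD[m]$. There is an element
$\sD'\in\bD[m,k]$ which satisfies
$$[x(k),y](\sD)=y(\sD')$$
for all $k\in\Z$ and all states $y$ with framing $A_0$.
\end{Lemma}

\begin{proof}
Let $E$ be the sheaf of $x$, with curve class $\beta'$. By definition,
$$\sD'=\Res_z\ (x\otimes\mathrm{id})\Big(\sD\big(E(k)e^z+F\big)\cdot
\eu\big(\RHom(F-A_0,E(k)e^z)\big)\Big).$$
Since $A_0$ has rank 0, the rank of $\RHom(F-A_0,E(k))$ is $L\cdot\beta'$,
independent of $k$. The Chern classes of the complex are polynomial in $k$ and $m$.
The first factor is polynomial in $k$, $m$, and $z$. The residue therefore involves
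a fixed finite set of Chern classes and is polynomial in $k$ and $m$.
\end{proof}

\subsection{Proof of Theorems \ref{rat} and \ref{inf}}
Fix an irrational number $\mu_0$. Let $1+\Pi_k$ be the composition of the operators
$W_\mu$ over the walls between $\mu_0+k$ and $\mu_0+k+1$. The operator $\Pi_0$ is a
finite sum of compositions of brackets with curve states $x$ of positive degree. By
Proposition \ref{wc}, $\Pi_k$ is obtained by replacing each $x$ with $x(k)$. By
\eqref{Lwc},
$$\sL^{\mu_0+k+1}=(1+\Pi_k)\,\sL^{\mu_0+k}.$$
We iterate in both directions, expanding $(1+\Pi_k)^{-1}$ as a geometric series:
\begin{align*}
\sL^{+\infty}&=\sum_{r=0}^c\ \sum_{0\leq k_1<\dots<k_r}
\Pi_{k_r}\cdots\Pi_{k_1}\,\sL^{\mu_0},\\
\sL^{-\infty}&=\sum_{r=0}^c(-1)^r\sum_{0>k_1\geq\dots\geq k_r}
\Pi_{k_r}\cdots\Pi_{k_1}\,\sL^{\mu_0}.
\end{align*}

Only finitely many terms of $\sL^{\mu_0}$ are involved, by Lemma \ref{limits}(a). By
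Lemma \ref{poly}, $\ZZ(\Pi_{k_r}\cdots\Pi_{k_1}\sL^{\mu_0})$ is then a finite sum of
expressions
$$f(k_1,\dots,k_r)\ q^{n_0+k_1d_1+\dots+k_rd_r},$$
where $f$ is a polynomial over $\K((m^{-1}))$ and all $d_j>0$. The same expressions
are valid for all $(k_1,\dots,k_r)\in\Z^r$.

We change variables by
$$l_1=k_1,\qquad l_j=k_j-k_{j-1}-1\quad(j>1).$$
The two domains of summation become $\{\text{all }l_j\geq0\}$ and
$\{\text{all }l_j<0\}$. Up to a fixed power of $q$, the summand is a polynomial in
the $l_j$ multiplied by $\prod_jq_j^{l_j}$, where $q_j=q^{d_j+\dots+d_r}$. For
$a\geq0$, the two series
$$\sum_{l\geq0}l^aq_j^l\qquad\text{and}\qquad-\sum_{l<0}l^aq_j^l$$
are the expansions at $0$ and $\infty$ of the rational function
$(q_j\frac{d}{dq_j})^a\frac1{1-q_j}$.

We conclude that $\ZZ(\sL^{+\infty})$ and $\ZZ(\sL^{-\infty})$ are the expansions at
$0$ and $\infty$ of a single rational function. The denominator is a product of a
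power of $q$ and factors $1-q^d$ with $1\leq d\leq c$. By localization, the
coefficients of $\ZZ(\sL^{+\infty})$ lie in $\K(m)\subset\K((m^{-1}))$, so the
coefficients of the numerator do as well. Both Theorems now follow from
Lemma \ref{interp}. \qed

\subsection{Number of tautological factors}

\begin{Proposition}\label{sharp}
Replace $\st(F)$ by $\st(F)^r$ in the definition of
$\ZZ^Y_{\gamma,\beta}(q\,|\,\sD)$. For $r=0$, the series is always a Laurent
polynomial. For each $r\geq2$, there is a toric example which is not rational.
\end{Proposition}

\begin{proof}
If $y$ has framing $\OO$ and $\alpha$ has Euler characteristic $n$, the factor
\eqref{omega} in $[\sM_\alpha,y]$ is $O(z^{-n})$. So $[\sM_\alpha,y](\sD)=0$ once $n$
is large in terms of $\sD$. By Proposition \ref{wc}, the Laurent polynomial
$\ZZ(\sB^\mu(\OO))$ is independent of $\mu$ for $\mu\gg0$. The case $r=0$ follows.

For $r\geq2$, let $Y$ be the total space of $\OO(-1)^{\oplus2}\oplus\OO$ over
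$\mathbf P^1$. Take $L=\OO$, $\sD=1$, and the class of the zero section. The moduli
space $\mathbf P^{n-1}\times\C$ is nonsingular of the virtual dimension. If $s$ is
the weight of $\C$, the coefficient of $q^n$ is a polynomial in $m$ with leading term
$$\pm\frac1s\binom{rn}{n-1}\,m^{(r-1)n+1}.$$
Suppose the series is rational. Rescaling $q$ by $m^{1-r}$ and taking leading terms
in $m$ gives a linear recurrence with constant coefficients for the signed binomial
coefficients. No such recurrence exists, since their absolute values are asymptotic
to $C\rho^n/\sqrt n$ for positive constants $C$ and $\rho$.
\end{proof}

\section{Toric 3-folds}\label{red}

\subsection{Dimension reduction}
Let $Y=K_X$ with the orientation of Section \ref{orient}, and let $L=\OO_Y(X)$ be
the line bundle of the zero section. The torus $\T$ of $X$ acts on $Y$ and preserves
the 4-form. By Grothendieck-Riemann-Roch, each descendent of a sheaf on $X$ is a
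linear combination of descendents of its push-forward to $Y$. We regard descendent
insertions for $X$ as insertions for $Y$ in this way.

A $\T$-fixed stable pair with $\gamma=0$ determines a cycle $\zeta=\sum_ed_eC_e$
supported on the compact edges. Let $\ZZ^X_\zeta$ and $\ZZ^Y_\zeta$ be the
contributions of $\zeta$ to the localization formulas. For a fixed point
$\mathsf p\in Y$, the descendent $\tau_1(\mathsf p)$ restricts to a scalar which
determines the multiplicities of the four edges at $\mathsf p$. A polynomial in these
descendents, invariant under $\sD\mapsto\sD^*$, therefore isolates $\zeta$. Hence
Theorem \ref{rat} and \eqref{fe} hold for each $\ZZ^Y_\zeta$.

The specialization $m=0$ can fail to give the 3-fold series if the support of
$\zeta$ has loops. We therefore treat trees first. Let
$d_\zeta=\int_\zeta c_1(X)=-L\cdot\zeta$.

\begin{Proposition}\label{tree}
If $\zeta$ is supported on a tree of edges of $X$, the coefficients of $\ZZ^Y_\zeta$
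are regular at $m=0$, and
$$\ZZ^Y_\zeta(q\,|\,\sD)\big|_{m=0}=(-1)^{d_\zeta}\,\ZZ^X_\zeta(-q\,|\,\sD).$$
\end{Proposition}

\begin{proof}
Let $P'\subset P$ be the loci of fixed stable pairs with cycle $\zeta$ and Euler
characteristic $n$ on $X$ and $Y$ respectively.

We claim $H^1(F\otimes L)^\T=0$ on $P$. The group is a quotient of $H^1(L|_Z)^\T$,
which we compute with the cover of $Z$ by the charts at the vertices. The double
intersections correspond to the edges, and there are no triple intersections. On
each vertex or edge chart, the invariant sections of $L$ are spanned by the canonical
section multiplied by nonnegative powers of the global function $x_1x_2x_3x_4$. So
restriction from a vertex to an incident edge is surjective on invariants. Induction
on the leaves of the tree shows the \v{C}ech differential is surjective.

Hence $K=R\Gamma(F\otimes L)^\T$ is a vector bundle on $P$, and $\st(F)$ is regular at
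$m=0$. Multiplying $s$ by the equation of $X$ gives a section of $K$. By the purity of
$F$, the zero scheme is $P'$.

We now follow the proof of the Lefschetz principle in \cite{Park} and keep track of
the sign. Scaling the fibers of $K_X$ fixes $P'$. By \eqref{filt}, the restriction of
$\bS$ to $P'$ splits into two weight spaces
$$\bS_0=\RHom_X(I_X,F),\qquad\bS_1=\bS_0^\vee[-2],$$
where $I_X=[\OO_X\to F]$. The summand $\bS_0$ is positive. After passing to an affine
bundle as in Section \ref{pull}, the derivative of the section of $K$ lifts to a map
$\bS_1^\T\to K$. Let $\bS_1'$ be the fiber of this map, and let
$\bS_0'=(\bS_1')^\vee[-2]$. Then $\bS_0'\oplus\bS_1'$ is a symmetric obstruction
theory on $P'$ whose reduction along $K[-1]$ is $\bS^\T$.

Since the scaling acts trivially on $P'$, the tangent spaces and the cone lie in the
weight space $\bS'_0$. So the cone is isotropic, and $\bS_1'$ has no cohomology in
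degree 0 at any point. By duality, $\bS_0'$ is a 2-term perfect obstruction theory.
Its $K$-theory class is the fixed part of
$$\bS_0-R\Gamma(F\otimes L)^\vee,$$
which is the class of the virtual tangent complex of $P_n(X,\beta)$. On a
quasi-projective scheme, the virtual class of a 2-term theory depends only on its
$K$-theory class \cite{Sie}. So $\bS'_0$ defines the usual class $[P']^{vir}$.

By Park's pull-back formula \cite[Theorem 0.1]{Park}, $\eu(K)\cap[P]^{vir}$ is the
push-forward of the Oh-Thomas class of $\bS_0'\oplus\bS_1'$, oriented with
$\bS_0^\T\oplus K[-1]$ positive. The orientation differs by $(-1)^{\rk K}$ from the
one with $\bS_0'$ positive, for which the Oh-Thomas class is $[P']^{vir}$. Hence
$$\eu(K)\cap[P]^{vir}=(-1)^{\rk K}\,[P']^{vir}.$$
The moving parts contribute $\eu(R\Gamma(F\otimes L)^{mov})/\eu(\bS_0^{mov})$. Up to
the sign given by the rank of the numerator, this is the inverse Euler class of the
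virtual normal bundle of $P'$ in $P_n(X,\beta)$. The total sign is
$(-1)^{\chi(F\otimes L)}=(-1)^{n-d_\zeta}$.
\end{proof}

For a sheaf $G$ on $X$, the specialization of $G^*$ at $m=0$ is the push-forward of
$\mathcal{E}xt^2_X(G,\OO_X)$. So $\sD\mapsto\sD^*$ multiplies the 3-fold descendent
$\tau_k(\eta)$ by $(-1)^k$. Let
$$\mathcal R=\K\big[\,q^{\pm1},\ (1-q^d)^{-1}\ \big|\ d\geq1\,\big].$$
By Theorem \ref{rat}, equation \eqref{fe}, and Proposition \ref{tree}, we have for
every tree $\zeta$
\begin{equation}\label{treefe}
\ZZ^X_\zeta(q\,|\,\sD)\in\mathcal R,\qquad
\ZZ^X_\zeta(q^{-1}\,|\,\sD)=q^{-d_\zeta}\,\ZZ^X_\zeta(q\,|\,\sD^*).
\end{equation}

\subsection{Proof of Theorem \ref{three}}
We must extend \eqref{treefe} to all cycles $\zeta=\sum_ed_eC_e$ on $X$. By
linearity, we may assume $\sD=\prod_v\sD_v$, where $\sD_v$ is a monomial in the
descendents of the fixed point $v$. The vertex formula of \cite{PT} has the form
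\begin{equation}\label{vertex}
\ZZ^X_\zeta(q\,|\,\sD)=\sum_{|\lambda_e|=d_e}\ \prod_v
\mathsf V_v\big(\sD_v\,\big|\,(\lambda_e)_{e\ni v}\big)\prod_e\mathsf E_e(\lambda_e).
\end{equation}
We regard the edge term $\mathsf E_e$ as an invertible diagonal matrix indexed by the
partitions of $d_e$. Let $\mathcal P(d_e)$ be the number of partitions.

Let $e$ be an edge with $d_e>0$ and vertices $v$ and $v'$. Choose $\mathcal P(d_e)$
descendent monomials at each of the two vertices. Let $\mathsf U$ and $\mathsf U'$ be
the resulting square matrices of 1-leg vertices, with columns indexed by partitions.
The entries of
$$\mathsf T_e=\mathsf U\,\mathsf E_e\,(\mathsf U')^{t}$$
are series for the tree $d_eC_e$. The constant term of a 1-leg vertex is the value of
the insertion on the monomial curve of the partition. Since the Chern character
distinguishes these curves, the monomials can be chosen with $\det\mathsf T_e\neq0$.
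For every such choice,
$$\mathsf E_e=\big(\mathsf E_e(\mathsf U')^t\big)\cdot\mathsf T_e^{-1}\cdot
\big(\mathsf U\,\mathsf E_e\big).$$

We substitute this identity in \eqref{vertex} and attach the outer factors to the
adjacent vertices. The term at $v$ becomes a series for the tree
$\sum_{e\ni v}d_eC_e$. So $\ZZ^X_\zeta$ is the contraction of series for these trees
with the matrices $\mathsf T_e^{-1}$. By \eqref{treefe}, $\ZZ^X_\zeta$ is rational, and
\begin{equation}\label{den}
\prod_e\det\mathsf T_e\cdot\ZZ^X_\zeta(q\,|\,\sD)\in\mathcal R.
\end{equation}

Under $q\mapsto q^{-1}$, the sign of each auxiliary monomial appears twice and
cancels. Each edge occurs in two of the trees and in one inverse matrix, so the
powers of $q$ multiply to $q^{-d_\zeta}$. The functional equation follows.

It remains to locate the poles. Let $\mathfrak a_e\subset\mathcal R$ be the nonzero
ideal generated by $\det\mathsf T_e$ for all choices of monomials. On the cycle
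$d_eC_e$, Riemann-Roch and localization express $n$ as a linear combination of $1$,
$\tau_1(v)$, and $\tau_1(v')$. Applying $q\frac d{dq}$ to $\det\mathsf T_e$ therefore
gives a linear combination of determinants of the same kind, each with at most one
row or column changed. So $\mathfrak a_e$ is preserved by $q\frac d{dq}$.

The ring $\mathcal R$ is a principal ideal domain. A generator of $\mathfrak a_e$
divides its own derivative, so has no zeros on $\operatorname{Spec}\mathcal R$. Hence
$\mathfrak a_e=\mathcal R$. Since the choices for different edges are independent,
\eqref{den} implies $\ZZ^X_\zeta(q\,|\,\sD)\in\mathcal R$. Summing over the finitely
many cycles of class $\beta$ completes the proof. \qed

\end{document}
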